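\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{parskip,amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\GL}{GL}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\MM}{\mathbb{M}}
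\newcommand{\DD}{\mathbb{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}

\title{A $p$-adic monodromy theorem for arbitrary local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every $\Z_p$-local system on a smooth rigid space over a $p$-adic field with algebraically closed residue field is semistable up to a constant. \'Etale locally, its extension of scalars to $B_e$ is a quotient of a semistable local system tensored with a $B_e$-representation of the Galois group of the base. No de Rham hypothesis is needed. The main step is a theorem of the fixed part over the Fargues--Fontaine curve. It also implies that any two stalks of a local system differ only by a de Rham $B_e$-representation.
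\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a complete discretely valued field of mixed characteristic $(0,p)$ with perfect residue field $k$, and let $C$ be its completed algebraic closure. Pentland's prismatic Riemann--Hilbert correspondence \cite{Pen26} describes constructible $\Z_p$-sheaves on a normal crossings stratification by Laurent crystals, extending the description of local systems in \cite{BS23,MW25}. One of its aims is to make $C_{\st}$-type comparison theorems accessible for such sheaves.

There is an obstacle to this on a single stratum. Laurent crystals describe all local systems, while crystalline methods apply to semistable ones. Du \cite{Du26} recently proved that a de Rham local system is semistable \'etale locally, which is the relative form of Berger's monodromy theorem \cite{Ber02}. A general local system is not de Rham, as one already sees over a point.

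In this article we prove that what happens over a point is the only obstruction. The statement uses Fontaine's ring $B_e=B_{\mathrm{cris}}^{\varphi=1}$ and the corresponding period sheaf $\BB_e$. Nothing is lost for semistable comparisons by extending scalars to $B_e$, since $B_e\subset B_{\st}$. Throughout, $X$ is a smooth rigid space over $K$ and $\LL$ is an \emph{arbitrary} $\Z_p$-local system on $X$. We allow $p=2$ and any ramification of $K$, and we assume nothing about formal models.

\begin{mainthm}[Theorem \ref{thm:monodromy}]\label{A}
Assume that $k$ is algebraically closed, and let $z$ be any point of the adic space $X$. After a finite extension of $K$, there are an \'etale neighborhood $U$ of a point above $z$, a de Rham $\Z_p$-local system $\LL'$ on $U$ which is semistable at every classical point, a $B_e$-representation $P$ of $G_K$, and a surjection
\[P\otimes_{B_e}(\LL'\otimes\BB_e)\longrightarrow \LL\otimes\BB_e\]
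on $U$ which has a section over $U_C$.
\end{mainthm}

In particular, $H^i(U_C,\LL\otimes\BB_e)$ is a Galois-equivariant quotient of $P\otimes H^i(U_C,\LL'\otimes\BB_e)$ for all $i$. For general $k$ the theorem applies after an unramified base change, to which semistability is insensitive. The analogous statement with $\Q_p$ in place of $B_e$ is false (Example \ref{ex}).

If we ask for a de Rham factor instead of a semistable one, no localization is needed.

\begin{mainthm}[Theorem \ref{thm:global}]\label{B}
Assume that $k$ is algebraically closed and that $X$ is connected with a $K$-point. After a finite extension of $K$, there are a de Rham $\BB_e$-local system $\EE'$ on $X$ of the same rank as $\LL$, a $B_e$-representation $P$ of $G_K$, and a surjection $P\otimes_{B_e}\EE'\to\LL\otimes\BB_e$ which has a section over $X_C$.
\end{mainthm}

Both results rest on a theorem of the fixed part. The space $H^0(X_C,\LL\otimes\BB_\dR)$ consists of the horizontal sections of the Riemann--Hilbert connection of Liu and Zhu \cite{LZ17}. It is defined using only the formal neighborhood of one point of the Fargues--Fontaine curve. We show that it comes from the whole curve.

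\begin{mainthm}[Theorem \ref{thm:fixed}]\label{C}
If $X$ is connected, then $H^0(X_C,\LL\otimes\BB_e)$ is a finite free $B_e$-module, and
\[H^0(X_C,\LL\otimes\BB_e)\otimes_{B_e}B_\dR\xrightarrow{\ \sim\ }H^0(X_C,\LL\otimes\BB_\dR).\]
\end{mainthm}

For proper $X$ this follows from the primitive comparison theorem \cite{Sch13}. The content of Theorem \ref{C} is the case of an affinoid, where that theorem fails and $\LL$ need not overconverge. A consequence is the following rigidity statement.

\begin{mainthm}[Corollaries \ref{cor:stalks} and \ref{cor:tri}]\label{D}
Let $X$ be connected and let $x,y\in X(K)$. There are a de Rham $B_e$-representation $A$ and a $G_K$-equivariant surjection $A\otimes\LL_x\to B_e\otimes\LL_y$. In particular, if $K/\Q_p$ is finite and $\LL$ is potentially trianguline at one classical point, then it is so at every classical point.
\end{mainthm}

These results apply to each stratum of a constructible sheaf (see Corollary \ref{cor:cons}). We do not treat the gluing between strata, so we do not obtain a full $C_\st$ theorem for constructible sheaves.

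\textbf{Related work}. The closest earlier result is due to Petrov \cite{Pet23}. He proved that a geometrically irreducible local system on a smooth \emph{algebraic} variety is de Rham up to a character, and that the pro-algebraic geometric fundamental group is de Rham in a suitable sense. The idea in \S\ref{ss:algebra} is his: the failure to be de Rham is measured by horizontal endomorphisms, so it is invisible on their commutant. Petrov controls these endomorphisms with a compactification, and Theorem \ref{C} replaces that step. Theorem \ref{D} strengthens the pointwise rigidity theorem of \cite{LZ17}, whose methods we use, and complements Shimizu's constancy of generalized Hodge--Tate weights \cite{Shi18}.

For de Rham local systems, monodromy theorems were proved over fields with imperfect residue field \cite{Ohk13}, near classical points \cite{Shi22}, on curves \cite{DMY26}, and in general \cite{Du26}. Ohkubo's horizontal monodromy theorem in \cite{Ohk13} is a predecessor of our Proposition \ref{prop:gauss} for de Rham representations. We use Du's theorem once, in the last step of the proof of Theorem \ref{A}. Theorems \ref{B}, \ref{C} and \ref{D} do not depend on it. Bundles on relative Fargues--Fontaine curves are described by differential equations in \cite{ALRS26} and \cite{CLWYZ26}. We do not use those descriptions.

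\textbf{Overview of the proofs}. We first prove Theorem \ref{C} at the Gauss point of a polydisc. There, a modification of the bundle attached to $\LL$ has trivial geometric Galois action on its fiber at $\infty$. As in Colmez's proof of the monodromy theorem \cite{Col08}, we take the Harder--Narasimhan filtration and apply a theorem of Sen's type to its graded pieces. This version of Sen's theorem is proved in \S\ref{s:gauss}. It shows that the bundle is potentially an iterated extension of constant bundles. We handle the extensions by approximating a formal horizontal section by global sections on the curve (Lemma \ref{lem:approx}). Extending a section from the Gauss point to the polydisc is then a linear condition over the curve, and a lemma of Achinger reduces general $X$ to the polydisc.

In \S\ref{s:constant} we apply Theorem \ref{C} to $\End(\LL)$. The commutant $\Lambda$ of the geometric endomorphisms of $\LL\otimes\BB_e$ turns out to be de Rham. We construct a semistable $\Lambda$-module generically isomorphic to $\LL_x\otimes B_e$, and twisting by it gives $\EE'$.

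To apply Du's theorem we must return from $\BB_e$-coefficients to $\Z_p$-coefficients. This requires a filtration which is both admissible and Griffiths transversal. In \S\ref{s:monodromy} we construct one on every de Rham $\BB_e$-local system, \'etale locally and after adding Tate twists.

\textbf{Notation}. Rigid spaces are quasi-separated adic spaces, and sheaves are taken on the $v$-site. We normalize the valuation by $v(p)=1$. We fix $\epsilon=(1,\zeta_p,\zeta_{p^2},\dots)$ and put $t=\log[\epsilon]$. A \emph{connection} is a vector bundle with an integrable connection. For a $B_e$-module $W$ we put $W_\dR=W\otimes_{B_e}B_\dR$, and similarly for sheaves and over larger fields.

\section{Local systems over \texorpdfstring{$B_e$ and $B_\dR$}{Be and BdR}}

In this section we collect the known results that we need, and show that every local system is geometrically de Rham after tensoring with $\BB_\dR$.

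\subsection{The Fargues--Fontaine curve}

Let $S$ be affinoid perfectoid over $C$. We write $\BB(S)$ for the ring of functions on the usual $\varphi^{\Z}$-cover of the relative Fargues--Fontaine curve, and $\BB^I(S)$ for the functions on the part with radius in a compact interval $I$. We put $\BB_e(S)=\BB(S)[1/t]^{\varphi=1}$. These rings define $v$-sheaves, as do $\BB_\dR^+$ and $\BB_\dR$. Their values on a complete algebraically closed field $\Omega\supset C$ are written $B^I(\Omega)$, $B_e(\Omega)$ and so on, and we omit $\Omega$ when $\Omega=C$.

We use the following facts.
\begin{enumerate}
\item[(F1)] The rings $B^I(\Omega)$ and $B_e(\Omega)$ are principal ideal domains. We have $B_e(\Omega)+B_\dR^+(\Omega)=B_\dR(\Omega)$ and $B_e(\Omega)\cap B_\dR^+(\Omega)=\Q_p$. A vector bundle on the curve of $\Omega$ is the same as a $\varphi$-equivariant bundle on its cover. It is also the same as a pair $(W,\Xi)$, where $W$ is finite free over $B_e(\Omega)$ and $\Xi\subset W_\dR$ is a $B_\dR^+(\Omega)$-lattice. The global sections are $W\cap\Xi$. Every bundle is a sum of the stable bundles $\OO(\lambda)$, and these are defined over $C$ \cite{FF18,KL15}.

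\item[(F2)] The only $G_K$-stable ideals of $B_e$ are $0$ and $B_e$ \cite[\S10.1]{FF18}. By considering Fitting ideals, a finite $B_e$-module with a semilinear $G_K$-action is therefore free. So an equivariant map of such modules which is generically surjective is surjective.

\item[(F3)] A \emph{$B_e$-representation} is a finite free $B_e$-module $W$ with a continuous semilinear $G_K$-action. It is \emph{de Rham} if $W_\dR$ is spanned by invariants. In that case, after a finite extension of $K$, we have $W\otimes B_\st=D\otimes_{K_0}B_\st$ with $D=(W\otimes B_\st)^{G_K}$ and $K_0=W(k)[1/p]$. Conversely, every $(\varphi,N)$-module $D$ arises in this way from $W=(D\otimes B_\st)^{\varphi=1,N=0}$. See \cite[\S2.3]{Ber08} or \cite[Chapter 10]{FF18}.

\item[(F4)] The description of bundles by pairs also holds over $S$, with finite projective modules. Bundles on the relative curve, on its cover and over $\BB_\dR^+$ satisfy $v$-descent. The locus in $S$ where a bundle is geometrically trivial is open. Over this locus the bundle comes from a $\Q_p$-local system, which locally has a $\Z_p$-lattice. See \cite[\S\S7.4, 8.4, 8.5, 8.9]{KL15} and \cite[\S\S17.1, 19.5]{SW20}.
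\end{enumerate}

A \emph{$\BB_e$-local system} on $X$ is a $\BB_e$-module which is $v$-locally a direct summand of a finite free module. A $B_e$-representation gives one by descent along $X_C\to X$. A map over $X_C$ which commutes with $G_K$ descends to $X$.

\subsection{Connections}

For a connection $M$ on $X$ we put
\[\MM^+(M)=(M\otimes\OO\BB_\dR^+)^{\nabla=0},\qquad \MM(M)=\MM^+(M)[1/t].\]
These are locally free on the pro-\'etale site, so they extend to the $v$-site, and $\MM^+(M)/t=M\otimes\widehat\OO$ \cite[\S7]{Sch13}. We call a $\BB_e$-local system $\EE$ \emph{de Rham} if $\EE_\dR\simeq\MM(M)$ on $X$ for some $M$.

On a small affinoid $U$, the sections of the completed sheaf $\OO\BB_\dR$ over $U_C$ are $\OO(U)\widehat\otimes_KB_\dR$ \cite[\S3.1]{LZ17}. Each $B_\dR^+/t^n$ has a topological basis over $K$. For connected $X$ it follows that
\begin{equation}\label{eq:horizontal}
H^0(X_C,\MM(M))=H^0(X,M)^{\nabla=0}\otimes_KB_\dR.
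\end{equation}
If moreover $x\in X(K)$, then the connections on $X$ form a Tannakian category with fiber functor $M\mapsto M_x$. In particular a section in \eqref{eq:horizontal} is determined by its value at $x$.

We will often use the Noether--Deuring theorem: finite modules over a finite-dimensional algebra which become isomorphic over a field extension are isomorphic. The next lemma is the matching existence statement.

\begin{lemma}\label{lem:descent}
Let $G$ be a group of automorphisms of a field $F$ of characteristic zero. Assume that $E=F^G$ is complete discretely valued with algebraically closed residue field. Let $R$ be a finite-dimensional $E$-algebra, and let $W$ be a finite $R\otimes_EF$-module with a semilinear $G$-action commuting with $R$. Then $W\simeq D\otimes_EF$ as an $R\otimes_EF$-module, for some $R$-module $D$.
\end{lemma}

\begin{proof}
Let $n=\dim_FW$, and consider the affine $E$-scheme of $R$-module structures on $E^n$. After base change to $F$, the $\GL_n$-orbit of $W$ is locally closed and $G$-stable. The ideals of its closure and of its boundary are $G$-stable, hence defined over $E$. So the orbit descends to a homogeneous space under $\GL_n$ over $E$. The field $E$ is $C_1$ by Lang's theorem. Over such a field of characteristic zero, every homogeneous space under a connected linear group has a rational point \cite[III.2.4]{Ser97}.
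\end{proof}

\begin{proposition}\label{prop:connection}
Assume that $k$ is algebraically closed and that $X$ is connected with a point $x\in X(K)$. Then there are a connection $M$ on $X$ and an isomorphism $\LL\otimes\BB_\dR\simeq\MM(M)$ over $X_C$.
\end{proposition}

\begin{proof}
We use the theorem of Liu and Zhu that $D_\dR$ of any $\Z_p$-local system is a connection whose formation commutes with pullback to classical points (\cite[Theorem 3.9]{LZ17}; see \cite{DLLZ23} for general $K$). Let $V=\LL_x[1/p]$, regarded also as a local system pulled back from $\Spa K$. Put
\[R=(\End V\otimes B_\dR)^{G_K},\qquad D=D_\dR(\LL\otimes V^\vee),\qquad D'=D_\dR(V\otimes\LL^\vee).\]
The algebra $R$ acts horizontally on $D$ from the right, and $D_x=R$. Any two fiber functors become isomorphic over a field extension, so every classical fiber of $D$ is free of rank one over the corresponding base change of $R$. By Nakayama's lemma, $D$ is locally free of rank one over $R\otimes\OO_X$. Composition gives a horizontal map $D'\to\underline{\Hom}_{R\otimes\OO_X}(D,R\otimes\OO_X)$. It is an isomorphism at $x$, hence everywhere.

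A local generator $u$ of $D$ therefore admits a section $u'$ of $D'$ with $u'u=1$. So $u\colon V\otimes\OO\BB_\dR\to\LL\otimes\OO\BB_\dR$ is an isomorphism, as the ranks agree. This proves that the horizontal map
\[D\otimes_{R\otimes\OO_X}(V\otimes\OO\BB_\dR)\longrightarrow\LL\otimes\OO\BB_\dR\]
is an isomorphism. By Lemma \ref{lem:descent}, $V\otimes B_\dR\simeq M_0\otimes_KB_\dR$ for an $R$-module $M_0$. We put $M=D\otimes_RM_0$ and take horizontal sections over $X_C$.
\end{proof}

\section{Some results on Gauss fields}\label{s:gauss}

The \emph{Gauss field} in $T_1,\dots,T_d$ over $C$ is the completion of $C(T_1,\dots,T_d)$ for the Gauss norm. The \emph{strict Gauss field} is the completion of its maximal unramified extension. In this section $F$ is one of these two fields, $k_F$ is its residue field, $\Omega$ is its completed algebraic closure, and $G=\Gal(\overline F/F)$. Our goal is the following geometric analogue of Sen's theorem on $C$-admissible representations \cite{Sen73}. It is also related to Tsuzuki's finite monodromy theorem \cite{Tsu98}.

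\begin{theorem}\label{thm:sen}
Let $F$ be a strict Gauss field and let $V$ be a continuous finite-dimensional $\Q_p$-representation of $G$. If $V\otimes\Omega$ has a $G$-invariant basis, then $G$ acts on $V$ through a finite quotient.
\end{theorem}

\subsection{Kummer classes}

We recall Ax's estimate \cite{Ax70}, whose constant $p/(p-1)^2$ is at most $2$. If $b\in\Omega$ is fixed modulo $p^m\OO_\Omega$ by a closed subgroup $H\subset G$, then $b\in\Omega^H+p^{m-2}\OO_\Omega$.

For $f\in\OO_F^\times$ let $\kappa_f\colon G\to\Z_p$ be its Kummer character. Put $\kappa_i=\kappa_{T_i}$ and $\vartheta_i=T_i\,\partial/\partial T_i$. In the next lemma, $C$ may be any complete algebraically closed extension of $\Q_p$.

\begin{lemma}\label{lem:kummer}
The following hold.
\begin{enumerate}
\item Let $a_i\in\OO_F$ and $m\ge2$. If $\sum a_i\kappa_i$ is a coboundary with values in $\OO_\Omega/p^m$, then all $a_i$ lie in $p^{m-2}\OO_F$.
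\item For $f\in\OO_F^\times$, the cocycle $p\bigl(\kappa_f-\sum(\vartheta_if/f)\kappa_i\bigr)$ is a coboundary with values in $\OO_\Omega$.
\item We have $B_\dR(\Omega)^G=B_\dR$ and $B_e(\Omega)^G=B_e$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $F_\infty$ be the completion of $F(T_1^{1/p^\infty},\dots,T_d^{1/p^\infty})$, and write $\sum a_i\kappa_i(g)\equiv(g-1)b$. By Ax's estimate we may take $b\in\OO_{F_\infty}$ if we work modulo $p^{m-2}$. This ring is the completed sum of the $\OO_FT^\nu$ for $\nu\in(\Z[1/p]\cap[0,1))^d$. Projecting to $\nu=0$ gives $\sum a_i\kappa_i(g)\equiv0$ for all $g$, and $(\kappa_i)_i$ maps $G$ onto $\Z_p^d$.

(2) Let $\xi$ generate the kernel of $\theta$ on $\Ainf(C)$. The ring $\OO_F$ is $p$-completely ind-\'etale over $\OO_C[T^{\pm1}]$, so it lifts uniquely over $(\Ainf(C)/\xi^2)[T^{\pm1}]$. The lift has a unique map to $\Ainf(\Omega)/\xi^2$ which lifts the inclusion and sends $T_i$ to $[T_i^\flat]$. This map differs from its conjugate under $g$ by a derivation. So every $f\in\OO_F$ has a lift $\tilde f\in\Ainf(\Omega)/\xi^2$ with
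\begin{equation}\label{eq:lift}
(g-1)\tilde f=([\epsilon]-1)\sum_i\kappa_i(g)\,\vartheta_if.
\end{equation}
If $f$ is a unit, write $\tilde f/[f^\flat]=1+\xi a$. Then $(g-1)a=c\bigl(\sum(\vartheta_if/f)\kappa_i(g)-\kappa_f(g)\bigr)$, where $c=\theta(([\epsilon]-1)/\xi)$ has valuation $1/(p-1)\le1$.

(3) Let $b\in B_\dR^+(\Omega)$ be invariant, and scale it so that $f=\theta(b)\in\OO_F$. Comparing $b$ with $\tilde f$ modulo $t^2$ shows that $\sum(\vartheta_if)\kappa_i$ is a coboundary in $\Omega$. By (1), all $\vartheta_if$ vanish. This forces $f\in C$. Indeed, $F$ has an orthonormal basis over $C$ containing $1$. If $f\notin C$, we can thus translate and scale $f$ to have nonconstant reduction, and then one of its divided derivatives is nonzero. Now subtract from $b$ a lift of $f$ to $B_\dR^+$, divide by $t$, and repeat. This proves the first equality. The second follows, because by (F1) an element of $B_e(\Omega)\cap B_\dR$ differs from an element of $B_e$ by an element of $\Q_p$.
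\end{proof}

\begin{lemma}\label{lem:epp}
A finite extension $E$ of a strict Gauss field $F$ is a strict Gauss field in suitable coordinates, and $[k_E:k_F]=[E:F]$.
\end{lemma}

\begin{proof}
We may assume that $k$ is algebraically closed. After a finite extension of $K$, the extension descends to an extension $E_K/F_K$ of the same degree, where $F_K$ is the discretely valued analogue of $F$ over $K$. By Epp's theorem \cite{Epp73}, after a further finite extension a uniformizer of $K$ is a uniformizer of $E_K$. The residue field of $E_K$ is then of degree $[E:F]$ over $k_F$. It is the separable closure of a finitely generated field over $k$. Lift a separating transcendence basis of that field to $T'_1,\dots,T'_d\in E_K$. Then $E_K$ contains the analogue of $F_K$ in these coordinates. The two fields are complete and have the same uniformizer and residue field, so they are equal.
\end{proof}

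\subsection{Proof of Theorem \ref{thm:sen}}

Let $m\ge3$. We call a continuous $\rho\colon G\to\GL_n(\Z_p)$ \emph{$m$-small} if $\rho\equiv1\bmod p^m$ and there is $A\in\GL_n(\OO_\Omega)$ with $\rho(g)g(A)=A$ for all $g$. By Ax's estimate, $A$ is congruent modulo $p^{m-2}$ to some $A_0\in\GL_n(\OO_F)$. Replacing $A$ by $AA_0^{-1}$, we may always assume that $A\equiv1\bmod p^{m-2}$.

\begin{lemma}\label{lem:disc}
Let $\DD$ be a closed polydisc of radius $r\in|p|^{\Q}$ over a complete algebraically closed extension of $\Q_p$, and let $m\ge9$. Let $\rho\colon\pi_1(\DD)\to\GL_n(\Z_p)$ be trivial modulo $p^m$, and assume that its restriction to the Gauss field of $\DD$ is $m$-small. Then $\rho$ is trivial modulo $p^{m+1}$ on the concentric polydisc of radius $r|p|^{p^{9-m}}$.
\end{lemma}

\begin{proof}
We may assume $r=1$. Write $\rho=1+p^m\chi$. Modulo $p^m$, each entry of $\chi$ is a homomorphism. As $\DD$ has trivial Picard group, it is the Kummer class of a unit $f=1+\sum_{\nu\ne0}a_\nu T^\nu$, and all $|a_\nu|<1$.

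At the Gauss point write $A=1+p^{m-2}A'$. The equation $\rho(g)g(A)=A$ gives
\[p^2\chi(g)\equiv(1-g)A'\pmod{p^m}.\]
By Lemma \ref{lem:kummer}(2), $p^2\sum(\vartheta_if/f)\kappa_i$ is a coboundary modulo $p^m$. By Lemma \ref{lem:kummer}(1), $v(\nu_ia_\nu)\ge m-4$ for all $i$ and $\nu$. So either $v(a_\nu)\ge3$, or $p^{m-7}$ divides $\nu$. In the second case $|T^\nu|\le|p|^{p^2}$ on the smaller polydisc. Hence $|f-1|\le|p|^3$ there, and $f$ is a $p$th power.
\end{proof}

The losses of radius in this lemma are summable over $m$. We will apply it on a generic polydisc, and then enlarge the radius by Frobenius antecedents, in the manner of Christol and Dwork \cite{CD94}.

\begin{proof}[Proof of Theorem \ref{thm:sen}]
Put $m=d+12$. Let $\rho$ be the matrix of the action on $V$ and let $A\in\GL_n(\Omega)$ be the matrix of an invariant basis. Choose $c\ge0$ with $p^cA$ and $p^cA^{-1}$ integral. By Lemma \ref{lem:epp} we may pass to a finite extension of $F$ and assume $\rho\equiv1\bmod p^{m+2c}$. Ax's estimate gives a matrix $A_0$ over $F$ with $A_0A^{-1}\equiv1\bmod p^{m-2}$, so $\rho$ is $m$-small. It suffices to show that every $m$-small $\rho$ is trivial.

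For $r<1$ in $|p|^{\Q}$, let $\DD_r$ be the polydisc $|S_i-T_i|\le r$ over $\Omega$, with coordinates $S_i$. Taylor expansion
\[\tau(f)=\sum_\alpha\frac{\partial^\alpha f}{\alpha!}(S-T)^\alpha\]
defines a map $\DD_r\to\Spa F$, since divided derivatives preserve $\OO_F$. Let $\Pi_r(F)\subset G$ be the image of $\pi_1(\DD_r)$, based at the center. It is normal, because $G$ acts on $\DD_r$ preserving $\tau$ and the center.

\emph{Step 1: $\rho$ kills $\Pi_{r_0}(F)$, where $r_0=|p|^{1/p}$.} Suppose $\rho$ is trivial modulo $p^j$ on some $\DD_r$. Then it is $j$-small over the Gauss field of $\DD_r$, because that field contains $F$ through $\tau$ and we can use the same matrix $A$. So we may apply Lemma \ref{lem:disc} successively for $j=m,m+1,\dots$, starting from $r$ close to $1$. The claim follows from $\sum_{j\ge m}p^{9-j}\le2p^{-3}<1/p$.

\emph{Step 2: $\rho$ kills $\Pi_r(F)$ for all $r<1$.} Let $F'\subset F$ be the strict Gauss field in $T_1^p,\dots,T_d^p$, with Galois group $G'$. Then $F=F'(T_1,\dots,T_d)$ and $G'/G=\mu_p^d$. For $r>|\zeta_p-1|$, the pullback of $F/F'$ to the polydisc of radius $r^p$ attached to $F'$ is the connected cover $\DD_r$. Thus
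\[G'=G\cdot\Pi_{r^p}(F'),\qquad G\cap\Pi_{r^p}(F')=\Pi_r(F).\]
Taking $r=r_0$, Step 1 shows that $\rho$ extends to a representation $\rho'$ of $G'$ with the same image. The matrix $p^{-d}\sum_{g\in G'/G}\rho'(g)g(A)$ is invariant for $\rho'$. If we take $A\equiv1\bmod p^{m-2}$, it is congruent to $1$ modulo $p^{m-2-d}$. So $\rho'$ is again $m$-small. Consequently, if all $m$-small representations over strict Gauss fields in $d$ variables kill $\Pi_s$ for some $s\ge r_0$, then they all kill $\Pi_{s^{1/p}}$. We iterate.

\emph{Step 3: $\rho$ is trivial.} Otherwise its pro-$p$ image has a quotient of order $p$. This gives an extension $E/F$ of degree $p$ which splits over every $\DD_r$. So $\tau$ extends to a map from $E$ to the functions on the open polydisc. By integrality it carries $\OO_E$ into $\OO_\Omega[[S-T]]$, and it reduces to a map $k_E\to k_\Omega[[S-T]]$. By Lemma \ref{lem:epp}, $k_E=k_F(a^{1/p})$ with $a\notin k_F^p$. Then $\tau(a)$ is a $p$th power, so all $\partial a/\partial T_i$ vanish. This is impossible, as the $T_i$ form a $p$-basis of $k_F$.
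\end{proof}

\section{The theorem of the fixed part}

\subsection{The Gauss point}

We begin with an analogue of Dirichlet's approximation theorem, in which $B_e\subset B_\dR$ plays the role of $\Z\subset\mathbf R$.

\begin{lemma}\label{lem:approx}
Let $Q$ be a finite free $B_e$-module, let $\Xi\subset Q_\dR$ be a lattice, and let $s\in Q_\dR$. Then $s$ lies in the $B_\dR$-span of $Q\cap(B_\dR s+\Xi)$.
\end{lemma}

\begin{proof}
Let $Q'\subset Q$ be the saturated submodule spanned by this intersection. The intersection is the increasing union of the global sections of the bundles
\[\mathcal Q_j=(Q,\ \Xi+t^{-j}B_\dR^+s).\]
Global sections generically span the part of a bundle of nonnegative slope. So for large $j$, the submodule $Q'$ underlies that part of $\mathcal Q_j$, and the quotient bundle has degree at most zero. The $B_e$-module $Q/Q'$ of this quotient is independent of $j$. If $s\notin Q'_\dR$, its degree would tend to infinity with $j$.
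\end{proof}

\begin{proposition}\label{prop:gauss}
Let $F$ be the Gauss field, with $\Omega$ and $G$ as in \S\ref{s:gauss}. Let $(W,\Xi)$ be a $G$-equivariant bundle on the curve of $\Omega$ such that $\Xi/t\Xi$ has a $G$-invariant basis. Then $W^G$ is finite free over $B_e$, and $W^G\otimes_{B_e}B_\dR\to(W_\dR)^G$ is an isomorphism.
\end{proposition}

\begin{proof}
The Harder--Narasimhan filtration is $G$-stable. Let $\mathcal V_i$ be its graded pieces, of slopes $\lambda_i$, and put $V_i=\Hom(\OO(\lambda_i),\mathcal V_i)$. This is a finite-dimensional $\Q_p$-vector space, and $V_i\otimes\Omega$ is the fiber of $\mathcal V_i\otimes\OO(-\lambda_i)$ at $\infty$. A $G$-stable subquotient of $\Omega^n$ has an invariant basis, so $V_i\otimes\Omega$ has one. In particular the action on $V_i$ is continuous.

Let $H$ be the subgroup of the inertia group which acts trivially on all $V_i$. It is normal in $G$. By Theorem \ref{thm:sen} it is open in the inertia group, so $\Omega^H$ is a strict Gauss field by Lemma \ref{lem:epp}. It suffices to prove the conclusion for $H$. Indeed, $G$ then acts linearly on the finite free $B_e$-module $W^H$, and its invariants commute with flat base change.

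We have $\mathcal V_i\simeq\OO(\lambda_i)^{\oplus n_i}$ equivariantly for $H$. So $W$ is an iterated extension of $H$-modules of the form $B_e(\Omega)^r$. We induct on the number of steps, the case of one step being Lemma \ref{lem:kummer}(3). Consider
\[0\longrightarrow B_e(\Omega)^r\longrightarrow W\longrightarrow\overline W\longrightarrow0,\]
where $Q=\overline W{}^H$ is finite free over $B_e$ and $Q\otimes B_\dR=(\overline W_\dR)^H$. It follows at once that $W^H$ is finite free and that $W^H\otimes B_\dR\to(W_\dR)^H$ is injective.

For surjectivity, let $s\in(W_\dR)^H$ have image $\bar s\in Q\otimes B_\dR$. Multiply $\Xi$ by a power of $t$ so that
\[\Xi\cap B_\dR(\Omega)^r\subset tB_\dR^+(\Omega)^r.\]
Choose a $B_\dR^+$-lattice $\Xi_Q\subset Q\otimes B_\dR$ inside the image of $\Xi$. We claim that every $q\in Q\cap(B_\dR\bar s+\Xi_Q)$ lifts to $W^H$.

Write $q=\beta\bar s+\bar u$ with $\beta\in B_\dR$ and $\bar u\in\Xi_Q$. Lift $\bar u$ to $u\in\Xi$ and $q$ to $\tilde q\in W$. Then $b=\tilde q-\beta s-u$ lies in $B_\dR(\Omega)^r$. By (F1) we may change the lift $\tilde q$ so that $b\in B_\dR^+(\Omega)^r$. For $h\in H$ we have
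\[(h-1)\tilde q=(h-1)b+(h-1)u.\]
Since $\bar u$ is invariant, the last term lies in $tB_\dR^+(\Omega)^r$. The left side lies in $B_e(\Omega)^r$ and the right side in $B_\dR^+(\Omega)^r$. So $\chi(h)=(h-1)\tilde q$ is a homomorphism $H\to\Q_p^r$, and $\chi(h)=(h-1)\theta(b)$. The unipotent representation defined by $\chi$ thus satisfies the hypothesis of Theorem \ref{thm:sen}. It has finite image, so $\chi=0$. This proves the claim.

By Lemma \ref{lem:approx}, $\bar s$ now lifts to $W^H\otimes B_\dR$. Subtracting a lift reduces us to $s\in(B_\dR(\Omega)^r)^H=B_\dR^r$, which is in the image.
\end{proof}

\subsection{From the Gauss point to a smooth space}

\begin{theorem}\label{thm:fixed}
Let $X$ be connected. Then $H^0(X_C,\LL\otimes\BB_e)$ is finite free over $B_e$, and its base change to $B_\dR$ is $H^0(X_C,\LL\otimes\BB_\dR)$.
\end{theorem}

\begin{proof}
The statement concerns $X_C$, so we may assume that $k$ is algebraically closed.

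\emph{The polydisc.} Let $X$ be the closed unit polydisc, with Gauss field $F$ over $C$. Proposition \ref{prop:connection} provides the lattice $\MM^+(M)\subset\LL\otimes\BB_\dR$ over $X_C$, whose reduction is $M\otimes\widehat\OO$. So Proposition \ref{prop:gauss} applies. The module $Q=H^0(\Spa F,\LL\otimes\BB_e)$ is finite free, and $Q_\dR=H^0(\Spa F,\LL\otimes\BB_\dR)$.

Let $S=\Spa C\langle T^{1/p^\infty}\rangle$, and let $\eta=\Spa F_\infty$ be its Gauss point. Choose a $k$-basis $(u_j)_{j\in J}$ of the perfection of $k(T^\flat)$ which extends a basis $(u_j)_{j\in J_0}$ of the perfection of $k[T^\flat]$. Then $\Ainf(\eta)$ is the completed direct sum of the $\Ainf(C)[u_j]$, as one checks modulo $p$ and a pseudouniformizer. Hence
\[\BB^I(\eta)=\widehat{\bigoplus}_{j\in J}B^I\,[u_j],\qquad \BB_\dR^+(\eta)/t^n=\widehat{\bigoplus}_{j\in J}(B_\dR^+/t^n)[u_j].\]
The corresponding rings for $S$ are the sums over $J_0$. By (F4), $(\LL\otimes\BB^I)(S)$ is a direct summand of some $\BB^I(S)^n$. Its formation commutes with passing to $\eta$, shrinking $I$, and completing at $\infty$ when $\infty$ has radius in $I$. In particular, restriction from $S$ to $\eta$ is injective. Its image is cut out by the vanishing of the coordinates indexed by $(J\smallsetminus J_0)\times\{1,\dots,n\}$. The same coordinates cut out the image over smaller intervals and over $\BB_\dR^+$.

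Extend $Q$ to a bundle $\HH$ on the curve of $C$, using a lattice which maps into $\LL\otimes\BB_\dR^+$. Its module $\HH(I)$ of sections over $B^I$ then maps to $(\LL\otimes\BB^I)(\eta)$. Let $\HH'(I)$ be the preimage of $(\LL\otimes\BB^I)(S)$. It is the common kernel of a family of linear forms $\HH(I)\to B^I$, and these span a finitely generated module. So $\HH'(I)$ is saturated, and its formation commutes with the flat base changes to smaller intervals and to $B_\dR^+$. The $\HH'(I)$ are compatible with $\varphi$ by their definition. They therefore form a subbundle $\HH'\subset\HH$.

Let $Q'\subset Q$ be the $B_e$-module of $\HH'$. By the base change just noted, $Q'_\dR$ consists of the elements of $Q_\dR$ which extend to $S$. So $Q'_\dR$ contains $H^0(X_C,\LL\otimes\BB_\dR)$. On the other hand, an element of $Q'$ extends to a section of $\LL\otimes\BB_e$ over $S$. This section is invariant under $\Gamma=\Z_p(1)^d$, because it is so at $\eta$. The maps $S\to X_C$ and $\Gamma\times S\to S\times_{X_C}S$ are $v$-covers, so it descends to $X_C$. This proves surjectivity. Freeness and injectivity follow from $H^0(X_C,\LL\otimes\BB_e)\subset Q$.

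\emph{The general case.} An affinoid with an \'etale map to the unit polydisc has a finite \'etale map to it \cite[Proposition 6.10]{Ach17}. Pushing $\LL$ forward proves the theorem for such affinoids. For quasicompact $X$, both sides are equalizers of finite products over such affinoids, and $B_\dR$ is flat over $B_e$.

For any connected $X$, we may extend $K$, pass to a component, and assume there is $x\in X(K)$. Then $X$ is the filtered union of its connected quasicompact opens $U\ni x$. By \eqref{eq:horizontal}, each $H^0(U_C,\LL\otimes\BB_e)$ embeds in $\LL_x\otimes B_e$, and by (F2) it is saturated there. These submodules decrease with $U$, so they are eventually constant. The theorem follows.
\end{proof}

\section{Removing the constant part}\label{s:constant}

In this section $X$ is connected and $x\in X(K)$. We put $\EE=\LL\otimes\BB_e$ and $W=\LL_x\otimes B_e$. Until \S\ref{ss:rigidity} we assume that $k$ is algebraically closed.

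\subsection{The monodromy algebra}\label{ss:algebra}

Let $\ZZ=\End(\EE|_{X_C})$. Evaluation at $x$ embeds it in $\End_{B_e}(W)$ as a $G_K$-stable subalgebra. Let $\Lambda=\End_\ZZ(W)$ be its commutant. Both algebras are $B_e$-representations.

Fix an isomorphism $\EE_\dR\simeq\MM(M)$ over $X_C$ as in Proposition \ref{prop:connection}. Let $Z$ be the $K$-algebra of horizontal endomorphisms of $M$, and put $\Lambda_K=\End_Z(M_x)$. Theorem \ref{thm:fixed} for $\End(\LL)$, together with \eqref{eq:horizontal}, gives
\begin{equation}\label{eq:Z}
\ZZ_\dR=Z\otimes_KB_\dR,\qquad\text{hence}\qquad\Lambda_\dR=\Lambda_K\otimes_KB_\dR.
\end{equation}

\begin{lemma}\label{lem:Lambda}
The representation $\Lambda$ is de Rham, with $(\Lambda_\dR)^{G_K}=\Lambda_K$. Moreover $\End_\Lambda(W)=\ZZ$.
\end{lemma}

\begin{proof}
The sheaf $\EE_\dR\simeq\MM(M)$ on $X_C$ has two semilinear $G_K$-actions, one from each side. The two actions of $g$ differ by an automorphism $c_g\in(Z\otimes B_\dR)^\times$. So $g$ acts on $W_\dR=M_x\otimes B_\dR$ by $c_g\circ(1\otimes g)$. Both factors commute with $\Lambda_K$, which proves the first assertion.

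By Tannakian duality, $Z$ is the commutant of the differential Galois group of $M$ at $x$. So $Z$ equals its own double commutant in $\End(M_x)$. The inclusion $\ZZ\subset\End_\Lambda(W)$ is therefore an equality over $B_\dR$, and we conclude by (F2).
\end{proof}

By (F3), we may extend $K$ so that $\Lambda\otimes B_\st=\Lambda_0\otimes_{K_0}B_\st$. Here $\Lambda_0$ is a $K_0$-algebra with a semilinear automorphism $\varphi$ and a derivation $N$ satisfying $N\varphi=p\varphi N$. We have $\Lambda_0\otimes K=\Lambda_K$. Let $F_\st\subset B_\dR$ be the fraction field of $B_\st$, whose field of $G_K$-invariants is $K_0$.

\begin{lemma}\label{lem:module}
There is a $(\varphi,N)$-module $D$ with a compatible action of $\Lambda_0$ such that $D\otimes F_\st\simeq W\otimes F_\st$ as $\Lambda_0\otimes F_\st$-modules.
\end{lemma}

\begin{proof}
Lemma \ref{lem:descent} gives a $\Lambda_0$-module $D$ with such an isomorphism. We must equip it with $\varphi$ and $N$.

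The Frobenius of $W\otimes F_\st$ satisfies $\varphi(\lambda w)=\varphi(\lambda)\varphi(w)$, and its linearization is bijective. So $D$ and its Frobenius twist become isomorphic over $F_\st$. By Noether--Deuring they are isomorphic over $K_0$. This gives a semilinear bijection $\varphi$ of $D$ with $\varphi(\lambda w)=\varphi(\lambda)\varphi(w)$.

Consider the affine space of $K_0$-linear endomorphisms $\nu$ of $D$ with $[\nu,\lambda]=N(\lambda)$ for all $\lambda\in\Lambda_0$. It has an $F_\st$-point, namely the monodromy operator of $W\otimes F_\st$ minus the operator $1\otimes N$ on $D\otimes F_\st$. So it has a $K_0$-point. It is preserved by the semilinear affine bijection $\nu\mapsto p\varphi\nu\varphi^{-1}$. Since $k$ is algebraically closed, $\Phi-1$ is surjective on every isocrystal with Frobenius $\Phi$. So this bijection has a fixed point, which we take as $N$.
\end{proof}

\subsection{The de Rham twist}

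\begin{theorem}\label{thm:global}
After a finite extension of $K$, there are a de Rham $\BB_e$-local system $\EE'$ on $X$ of the same rank as $\LL$, a $B_e$-representation $P$, and a surjection $P\otimes_{B_e}\EE'\to\EE$ which has a section over $X_C$.
\end{theorem}

\begin{proof}
Take $D$ as in Lemma \ref{lem:module}, and put $W'=(D\otimes B_\st)^{\varphi=1,N=0}$. This is a $B_e$-representation with a compatible action of $\Lambda$. Put
\[P=\Hom_\Lambda(W',W),\qquad Q=\Hom_\Lambda(W,W').\]
The composition maps $P\otimes Q\to\End_\Lambda(W)=\ZZ$ and $Q\otimes P\to\End_\Lambda(W')$ are equivariant. They are surjective over $F_\st$, hence surjective by (F2). The second surjectivity says that $W'$ is a direct summand of some $W^n$ as a $\Lambda$-module. So $Q$ is a direct summand of $\ZZ^n$ as a right $\ZZ$-module, and $Q\otimes_\ZZ W=W'$.

The action of $\ZZ$ on $\EE|_{X_C}$ is compatible with $G_K$. We may therefore define
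\[\EE'=Q\otimes_\ZZ\EE\]
as a sheaf on $X$. Over $X_C$ it is a direct summand of $\EE^n$, so it is a $\BB_e$-local system. Its fiber at $x$ is $W'$. There is a map
\[P\otimes\EE'\longrightarrow\EE,\qquad a\otimes b\otimes e\longmapsto(ab)e.\]
Writing $1=\sum a_ib_i$ in $\ZZ$, we obtain the section $e\mapsto\sum a_i\otimes b_i\otimes e$ over $X_C$.

It remains to prove that $\EE'_\dR\simeq\MM(M)$ on $X$. Over $X_C$, both sheaves are direct summands of powers of $\MM(M)$. By \eqref{eq:Z} and Lemma \ref{lem:Lambda}, the fiber at $x$ is a fully faithful functor from such summands to $\Lambda_\dR$-modules. The two fibers are $D\otimes_{K_0}B_\dR$ and $M_x\otimes_KB_\dR$, with $G_K$ acting through $B_\dR$ in both. They are isomorphic as $\Lambda_\dR$-modules. By Noether--Deuring, $D\otimes K\simeq M_x$ as $\Lambda_K$-modules. This gives an equivariant isomorphism of the fibers. Its unique extension over $X_C$ is then equivariant, so it descends to $X$.
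\end{proof}

\begin{example}\label{ex}
The extension of scalars to $\BB_e$ cannot be omitted. Let $V$ be an irreducible $\Q_p$-representation of $G_K$ which is not de Rham, and such that $V\otimes C(-1)$ has an invariant vector $w\ne0$. For instance, for $K$ large enough, Lubin--Tate theory gives a character with values in a quadratic extension of $\Q_p$ which has one weight equal to that of the cyclotomic character and one nonintegral weight.

On the unit disc with coordinate $T$, regard $Tw$ as a section of $V\otimes t^{-1}\BB_\dR^+/\BB_\dR^+$. Its boundary under the fundamental exact sequence is an extension $\LL$ of $\Q_p$ by $V$. This extension is geometrically nonsplit, because $Tw$ is not constant and so does not come from $V\otimes B_e$. The Lie algebra of the geometric monodromy of $\LL$ is therefore $V$. Suppose $\LL$ were a subquotient of $\LL'\otimes V'$, with $\LL'$ a de Rham $\Z_p$-local system and $V'$ a representation of $G_K$. Then this Lie algebra would be a subquotient of $\End(\LL'_0)[1/p]$, hence de Rham.
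\end{example}

\subsection{Rigidity of stalks}\label{ss:rigidity}

We now allow any perfect residue field $k$.

\begin{corollary}\label{cor:stalks}
Let $y\in X(K)$. Then $A=\Hom_\ZZ(\LL_x\otimes B_e,\LL_y\otimes B_e)$ is a de Rham $B_e$-representation, and the evaluation map $A\otimes\LL_x\to B_e\otimes\LL_y$ is surjective.
\end{corollary}

\begin{proof}
Both assertions can be checked after restricting to the inertia group, so we may assume that $k$ is algebraically closed. By \eqref{eq:Z}, $A_\dR=\Hom_Z(M_x,M_y)\otimes B_\dR$. The elements $c_g$ from the proof of Lemma \ref{lem:Lambda} commute with $\Hom_Z(M_x,M_y)$, so this space consists of invariants. Thus $A$ is de Rham. The fiber functors at $x$ and $y$ on the Tannakian category generated by $M$ are isomorphic over $\overline K$. Hence $A_\dR$ contains an isomorphism. Evaluation is then generically surjective, and (F2) applies.
\end{proof}

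For $K/\Q_p$ finite, call a $B_e$-representation \emph{potentially trianguline} if it becomes an iterated extension of rank one objects after finite extensions of $K$ and of the coefficient field. A $p$-adic representation is potentially trianguline exactly when its base change to $B_e$ is.

\begin{corollary}\label{cor:tri}
Let $K/\Q_p$ be finite. A $\Z_p$-local system on a connected smooth rigid space over $K$ which is potentially trianguline at one classical point is so at every classical point.
\end{corollary}

\begin{proof}
We may extend $K$ and replace points by conjugates, so that two given points are rational and lie on the same component. Potentially trianguline $B_e$-representations are stable under tensor products and quotients. By (F3) they include the de Rham ones. Now apply Corollary \ref{cor:stalks}.
\end{proof}

\begin{corollary}\label{cor:cons}
Let $\mathcal F$ be a $\Z_p$-sheaf on a rigid space over $K$ which is lisse on each member of a finite stratification into connected smooth strata. After a finite extension of $K$, there is a single $p$-adic representation $V$ of $G_K$ with the following property. For every classical point $y$, the $G_{K(y)}$-module $\mathcal F_y\otimes B_e$ is a quotient of $A_y\otimes V$ for some de Rham $B_e$-representation $A_y$.
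\end{corollary}

\begin{proof}
Extend $K$ so that every component of every stratum has a rational point. Let $V$ be the sum of the rational stalks at these points, and apply Corollary \ref{cor:stalks} over $K(y)$.
\end{proof}

\section{The monodromy theorem}\label{s:monodromy}

\subsection{Returning to \texorpdfstring{$\Z_p$}{Zp}-coefficients}

The sheaf $\EE'$ of Theorem \ref{thm:global} is not given as the base change of a $\Z_p$-local system. The next theorem repairs this locally.

\begin{theorem}\label{thm:etale}
Let $\EE$ be a de Rham $\BB_e$-local system on $X$, and let $z\in X$. There are an \'etale neighborhood $U$ of $z$, a finite direct sum $V_1$ of Tate twists of $\Q_p$, and a de Rham $\Z_p$-local system $\LL'$ on $U$ such that
\[\LL'\otimes\BB_e\simeq\EE|_U\oplus(V_1\otimes\BB_e).\]
\end{theorem}

We first choose a filtration which is admissible at $z$, ignoring transversality. Adjoining $p^n$th roots of the coordinates makes its derivatives small. We then use the extra summands to correct it to a transversal filtration, much as free maps are used in Nash's embedding theorem.

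\begin{proof}
Write $\EE_\dR=\MM(M)$. We may assume that $X$ is affinoid, that $M$ is free, and that $X$ has \'etale coordinates $T_1,\dots,T_d\in\OO^+(X)^\times$. Let $\Omega\supset C$ be a completed algebraic closure of the residue field at $z$, and choose $T_i^\flat\in\Omega^\flat$. \'Etale neighborhoods will be neighborhoods of this geometric point.

For such a neighborhood $U$, evaluation lifts uniquely to a continuous $K$-algebra map
\[\sigma\colon\OO(U)\longrightarrow B_\dR^+(\Omega),\qquad\sigma(T_i)=[T_i^\flat].\]
We use the description $\OO\BB_\dR^+=\BB_\dR^+[[T_i-[T_i^\flat]]]$ of \cite[Proposition 6.10]{Sch13}. Setting the variables to zero identifies the value of $\MM^+(M')$ on $\Omega$ with $M'\otimes_\sigma B_\dR^+(\Omega)$, for any connection $M'$ on $U$. A Griffiths transversal filtration on $M'$ defines the lattice
\[\MM^+(M',\Fil)=\Fil^0(M'\otimes\OO\BB_\dR)^{\nabla=0}.\]
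By Taylor's formula, its value on $\Omega$ is $\sum_it^{-i}\Fil^iM'\otimes_\sigma B_\dR^+(\Omega)$.

We need two facts about the Banach algebras $B_\dR^+(\Omega)/t^\ell$.

(a) \emph{The union of the images of $\sigma$, over all $U$, is dense.} Its closure is a ring containing $\overline K$. Since $\overline K$ is dense in $B_\dR^+/t^\ell$ \cite{Col12}, the closure contains $t$. Its image in $\Omega$ is dense. By descending induction on $i$, it contains $t^iB_\dR^+(\Omega)/t^\ell$ for every $i$.

(b) \emph{Triviality is an open condition on bases.} Let $(W,\Xi_0)$ be a bundle on the curve of $\Omega$, and let $n_a$ be integers differing from one another by less than $\ell$. For a basis $(b_a)$ of $\Xi_0$, the bundle $(W,\sum_at^{-n_a}B_\dR^+(\Omega)b_a)$ depends only on the $b_a$ modulo $t^\ell$. The set of bases modulo $t^\ell$ for which it is trivial is open. Indeed, a convergent sequence of bases defines a bundle over the perfectoid space $\Spa\Omega\times(\N\cup\{\infty\})$, and we apply (F4).

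\emph{Step 1: an admissible basis.} A basis of $\EE(\Omega)$ spans a lattice for which the bundle is trivial. By elementary divisors, this lattice is $\sum_at^{-n_a}B_\dR^+(\Omega)b_a$ for a basis $(b_a)$ of $M\otimes_\sigma B_\dR^+(\Omega)$ and integers $n_a$. Put $n_{\min}=\min n_a$, $h_a=n_a-n_{\min}$ and $\ell=1+\max h_a$. By (a) and (b), we may perturb the basis so that $b_a=\sigma(e_a)$ for sections $e_a$ of $M$ over an \'etale neighborhood $U$, keeping the bundle trivial.

Let $V_1$ be the sum of the $\Q_p(|\alpha|-n_a)$ over all $a$ and all $\alpha\in\N^d$ with $1\le|\alpha|\le h_a$. Let $f_{a,\alpha}$ be the corresponding horizontal basis of $D_\dR(V_1)$, so that $f_{a,\alpha}$ has filtration degree $n_a-|\alpha|$. Put $\EE_1=\EE\oplus(V_1\otimes\BB_e)$, with connection $M_1=M\oplus\bigoplus\OO f_{a,\alpha}$. The basis $(\sigma(e_a),f_{a,\alpha})$, with the integers $n_a$ and $n_a-|\alpha|$, defines a trivial bundle with $B_e(\Omega)$-module $\EE_1(\Omega)$.

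\emph{Step 2: correcting the basis.} Let $j\ge1$, and put $\delta=p^j$ and $n=j\ell$. Let $U_j\to U$ be the finite \'etale cover obtained by adjoining $S_i=T_i^{1/p^n}$. Lift the geometric point so that $\sigma(S_i)=[(T_i^\flat)^{1/p^n}]$. Write $\partial_i$ for the covariant derivative along $\partial/\partial S_i$. For $0\le|\alpha|\le h_a$, define sections of $M_1$ over $U_j$ by
\[\tilde e_a=e_a+\sum_{1\le|\beta|\le h_a}\delta^{|\beta|}\frac{S^\beta}{\beta!}f_{a,\beta},\qquad\tilde e_{a,\alpha}=\delta^{-|\alpha|}\partial^\alpha\tilde e_a.\]
For $\alpha\ne0$ this gives
\[\tilde e_{a,\alpha}=f_{a,\alpha}+\delta^{-|\alpha|}\partial^\alpha e_a+\sum_{\beta\ge\alpha,\ \beta\ne\alpha}\delta^{|\beta-\alpha|}\frac{S^{\beta-\alpha}}{(\beta-\alpha)!}f_{a,\beta}.\]

We have $S_i\partial_i=p^n\vartheta_i$, where $\vartheta_i$ is the covariant derivative along $T_i\,\partial/\partial T_i$. For $\alpha\ne0$, the section $S^\alpha\partial^\alpha e_a$ is therefore $p^n$ times an integral linear combination of the sections $\vartheta^\gamma e_a$ with $\gamma\le\alpha$. These sections do not depend on $j$. The elements $\sigma(S_i)^{\pm1}$ lie in $\Ainf(\Omega)$, and $p^n\delta^{-|\alpha|}$ is divisible by $\delta$. Hence, modulo $t^\ell$ and as $j\to\infty$,
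\[\sigma(\tilde e_{a,0})\longrightarrow\sigma(e_a),\qquad\sigma(\tilde e_{a,\alpha})\longrightarrow f_{a,\alpha}\quad(\alpha\ne0).\]
Fix $j$ large. After shrinking $U_j$, the $\tilde e_{a,\alpha}$ form a basis of $M_1$. By (b), this basis and the integers $n_a-|\alpha|$ define a trivial bundle over $\Omega$.

\emph{Step 3: the local system.} Let $\Fil^iM_1$ be spanned by the $\tilde e_{a,\alpha}$ with $n_a-|\alpha|\ge i$. This filtration is Griffiths transversal. If $|\alpha|<h_a$, then $\partial_i\tilde e_{a,\alpha}=\delta\tilde e_{a,\alpha'}$ with $|\alpha'|=|\alpha|+1$. If $|\alpha|=h_a$, there is no condition, because $\Fil^{n_{\min}}M_1=M_1$.

The pair $(\EE_1,\MM^+(M_1,\Fil))$ is thus a bundle on the relative curve over $U_j$. It is trivial at our geometric point. By (F4), on an open neighborhood of that point it comes from a $\Z_p$-local system $\LL'$. We have $\LL'\otimes\BB_e=\EE_1$ and $\LL'\otimes\BB_\dR^+=\MM^+(M_1,\Fil)$. The second equality says that $\LL'$ is de Rham.
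\end{proof}

\subsection{Proof of the main theorem}

We use Du's theorem \cite[Theorem 1.4]{Du26} in the following form. If $\LL'$ is a de Rham local system on a smooth rigid space over $K$, then every adic point has an open neighborhood with a finite \'etale cover on which $\LL'$ is semistable at all classical points.

\begin{theorem}\label{thm:monodromy}
Assume that $k$ is algebraically closed. Let $\LL$ be any $\Z_p$-local system on $X$, and let $z\in X$. After a finite extension of $K$, there are an \'etale neighborhood $U$ of a point above $z$, a de Rham $\Z_p$-local system $\LL'$ on $U$ which is semistable at all classical points, a $B_e$-representation $P$, and a surjection $P\otimes_{B_e}(\LL'\otimes\BB_e)\to\LL\otimes\BB_e$ on $U$ which has a section over $U_C$.
\end{theorem}

\begin{proof}
After extending $K$ and passing to a component, we may assume that $X$ is connected and has a $K$-point. After a further extension, Theorem \ref{thm:global} gives a de Rham $\BB_e$-local system $\EE'$ and a surjection $P\otimes\EE'\to\LL\otimes\BB_e$ which is split over $X_C$. By Theorem \ref{thm:etale}, on an \'etale neighborhood $U$ of a point above $z$, the sheaf $\EE'$ is a direct summand of $\LL'\otimes\BB_e$ with $\LL'$ de Rham. By Du's theorem we may refine $U$ so that $\LL'$ is semistable at all classical points. The composite
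\[P\otimes(\LL'\otimes\BB_e)\longrightarrow P\otimes\EE'\longrightarrow\LL\otimes\BB_e\]
is the required surjection.
\end{proof}

\end{document}
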